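\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\scp}[2]{\langle #1, #2\rangle}
\newcommand{\e}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\sing}{\mathrm{s}}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\sgn}{sgn}

\title{Spectral Type and Multiplicity of Internal Waves in Smooth Planar Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine, up to unitary equivalence, the Poincar\'e operator $P=\Delta^{-1}\partial_2^2$ of every smooth planar domain with positively curved boundary. No assumption is made on the dynamics of the associated chess billiard. The spectral parameters with irrational rotation number carry no spectral measure. On each interval where the rotation number is rational, the absolutely continuous part of $P$ has Lebesgue spectrum of infinite multiplicity, and the singular part is equivalent to an explicit multiplication operator on the set of parabolic closed trajectories. The same description holds for non-convex domains at simple parameters. It follows that $P$ has no singular continuous spectrum if the domain is convex with real-analytic boundary, and that $P$ is purely absolutely continuous for a generic smooth domain with positively curved boundary.
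\end{abstract}

\section{Introduction}

Small oscillations of a rotating or uniformly stratified ideal fluid in a two-dimensional container $\Omega$ are described by the equation
\begin{align} \label{eq:Sobolev}
\partial_t^2\Delta u+\partial_2^2u=0, \qquad u|_{\partial\Omega}=0.
\end{align}
It can be written as $\partial_t^2u+Pu=0$, where the Poincar\'e operator $P=\Delta^{-1}\partial_2^2$ is bounded and self-adjoint on $H^1_0(\Omega)$. The spectrum of $P$ is always $[0,1]$ \cite{ralston1973}, but its type is very sensitive to the shape of $\Omega$. It is pure point for an ellipse, whereas wave attractors \cite{maas1997,cdv2020} produce continuous spectrum. The problem of determining the spectral type goes back to Sobolev \cite{sobolev1954} and Aleksandryan \cite{aleksandryan1960}. We solve it, and also determine the multiplicity, for all smooth domains with positively curved boundary.

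For $\lambda\in(0,1)$, the equation $Pu=\lambda u$ is a Dirichlet problem for a wave equation. Following its two families of characteristics alternately defines a diffeomorphism $b_\lambda$ of $\partial\Omega$, the chess billiard. The rotation number of $b_\lambda$ is monotone in $\lambda$. Typically, it takes each rational value on an interval, and the irrational values fill out a Cantor set.

Our first result (Theorem~\ref{thm:Irrational}) states that the spectral projection of the set of parameters with irrational rotation number is zero. Our second result (Theorem~\ref{thm:Rational}) describes $P$ on the set where the rotation number has a given rational value. Together, they express the spectral type and the multiplicity in terms of closed trajectories. In particular, real-analytic convex domains have no singular continuous spectrum (Theorem~\ref{thm:Analytic}), and the spectrum is generically purely absolutely continuous (Theorem~\ref{thm:Generic}).

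The proofs rest on a reduction of the resolvent equation to a cohomological equation for $b_\lambda$. Such reductions go back to John \cite{john1941} and are also used in \cite{li2023,cdv2024}. The point of our version is that the cohomological equation need only be solved approximately, with an error measured in $L^2(\partial\Omega)$. For irrational rotation numbers, we combine it with a theorem of Avila and Kocsard \cite{avila2011} on invariant distributions. For rational rotation numbers, we regularise an exact solution near the periodic points, on two different scales. This gives upper and lower resolvent bounds which match on the singular spectrum.

In earlier work, Dyatlov, Wang and Zworski \cite{dyatlov2021} proved a limiting absorption principle, and hence absolute continuity, near every $\lambda$ for which $b_\lambda$ is Morse--Smale, that is, has periodic points which are all hyperbolic. Colin de Verdi\`ere and Li \cite{cdv2024} (see also \cite{li2023}) showed that a parameter with irrational rotation number is not an eigenvalue, and that the spectral measures of smooth vectors vanish to high order at Diophantine parameters. These results do not decide whether there is singular continuous spectrum at Liouville rotation numbers or at non-hyperbolic periodic points. The idea of superposing waves carried by closed trajectories is due to Aleksandryan and Zelenyak \cite{aleksandryan1960,zelenyak1970}, and Fokin \cite{fokin1994} showed that smooth convex domains can have singular continuous spectrum. Our lower bound (Proposition~\ref{prop:Lower}) is a quantitative form of that idea. The main new assertion is the converse, that closed trajectories account for the whole spectral measure.

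\subsection{Notation}

Throughout, $\Omega\subset\mathbb R^2$ is a bounded simply connected domain with $C^\infty$ boundary. After a dilation, which does not change $P$ up to unitary equivalence, the boundary has length one. We identify it with $\mathbb T=\mathbb R/\mathbb Z$ through a positively oriented arc-length parametrisation $x\mapsto y(x)$. A prime denotes the derivative in $x$, and $\|\cdot\|_2$ is the norm of $L^2(\mathbb T)$.

\subsubsection{The Poincar\'e Operator}

Let $\mathcal H=H^1_0(\Omega)$, with scalar product $\scp{u}{h}=\int_\Omega\nabla\overline u\cdot\nabla h$. The Laplacian is an isometry from $\mathcal H$ onto its dual $H^{-1}(\Omega)$, and $\Delta^{-1}$ denotes the inverse. The operator $P=\Delta^{-1}\partial_2^2$ satisfies $\scp{u}{Pu}=\int_\Omega|\partial_2u|^2$. Hence, $0\leq P\leq1$, and $0$ and $1$ are not eigenvalues. We have
\begin{align}
P-\lambda=\Delta^{-1}\Box_\lambda, \qquad \Box_\lambda=(1-\lambda)\partial_2^2-\lambda\partial_1^2.
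\end{align}
We use the dense subspace $\mathcal D=\mathcal H\cap C^\infty(\overline\Omega)=\Delta^{-1}C^\infty(\overline\Omega)$.

\subsubsection{Spectral Measures}

We write $E$ for the spectral measure of $P$, $E^\sing$ for its singular part, and $\mu_h=\scp{h}{E(\cdot)h}$. For a finite measure $\sigma$ on $\mathbb R$, we denote its singular part by $\sigma^\sing$ and set
\begin{align}
\Pi_\varepsilon\sigma(\lambda)=\int_{\mathbb R}\frac{\varepsilon\diff\sigma(t)}{(t-\lambda)^2+\varepsilon^2}, \qquad B_\varepsilon(\lambda)=[\lambda-\varepsilon,\lambda+\varepsilon].
\end{align}
Thus, $\sigma(B_\varepsilon(\lambda))\leq2\varepsilon\Pi_\varepsilon\sigma(\lambda)$ and $\Pi_\varepsilon\mu_h(\lambda)=\varepsilon\|(P-\lambda-\I\varepsilon)^{-1}h\|^2$.

\subsection{The Chess Billiard}
\label{ssec:Billiard}

Write $\lambda=\sin^2\alpha$, with $0<\alpha<\pi/2$, and set $\ell^\pm_\lambda(y)=y_1\cos\alpha\pm y_2\sin\alpha$. If $\partial_\pm$ are the partial derivatives in the coordinates $(\ell^+_\lambda,\ell^-_\lambda)$, then
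\begin{align} \label{eq:Factorisation}
\Box_\lambda=-4\lambda(1-\lambda)\partial_+\partial_-.
\end{align}
As in \cite{dyatlov2021}, we call $\lambda$ \textit{simple} if each of the functions $\ell^\pm_\lambda$ has exactly two critical points on $\partial\Omega$, both non-degenerate. This is an open condition. We fix an open interval $\mathcal J\subset(0,1)$ of simple parameters. If the boundary has positive curvature, we can take $\mathcal J=(0,1)$.

For $\lambda\in\mathcal J$, a level line of $\ell^\pm_\lambda$ which meets $\Omega$ does so in a single chord. Exchanging the endpoints of the chords defines orientation-reversing involutions $\gamma^\pm_\lambda$ of $\mathbb T$. They are smooth in $(\lambda,x)$ by the implicit function theorem, applied near a critical point to the difference quotient of $\ell^\pm_\lambda$. We lift them to $\mathbb R$, continuously in $\lambda$, and keep the same symbols. The lifts are again involutions, as they have fixed points. The chess billiard is $b_\lambda=\gamma^+_\lambda\circ\gamma^-_\lambda$, and $\rot(\lambda)\in\mathbb R$ is its rotation number. Both involutions conjugate $b_\lambda$ to its inverse.

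Let $x$ be non-critical, $\tilde x=\gamma^\pm_\lambda(x)$, and $d^\pm(x)=|y(\tilde x)-y(x)|$. Differentiating $\ell^\pm_\lambda(\tilde x)=\ell^\pm_\lambda(x)$ with respect to $\alpha$, and using that the chord leaves $\Omega$ at $\tilde x$, we find
\begin{align} \label{eq:Monotonicity}
\pm\partial_\alpha\gamma^\pm_\lambda(x)=\frac{d^\pm(x)}{|(\ell^\pm_\lambda)'(\tilde x)|}>0.
\end{align}
At a critical point, this quotient tends to twice the radius of curvature. Therefore, $\partial_\lambda b_\lambda>0$ everywhere, as is also shown in \cite{dyatlov2021}.

Let $\rho=p/q$ be in lowest terms, with $q\geq1$, and set
\begin{align}
T_\lambda(x)=b_\lambda^q(x)-p, \qquad v_\lambda(x)=T_\lambda(x)-x.
\end{align}
The function $v_\lambda$ is periodic, and $\partial_\lambda v_\lambda>0$. Hence, the set $\Gamma_\rho$ of all $x\in\mathbb T$ for which $v_\lambda(x)=0$ has a solution $\lambda\in\mathcal J$ is open, and the solution defines a smooth function
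\begin{align}
\Lambda_\rho:\Gamma_\rho\to\mathcal J.
\end{align}
Its range is $I_\rho=\rot^{-1}(\rho)$, a relatively closed subinterval of $\mathcal J$, which may be a point or empty. A point $x$ is periodic for $b_\lambda$ if and only if $\lambda=\Lambda_\rho(x)$ for some $\rho$. It is \textit{parabolic}, meaning that $T'_\lambda(x)=1$, if and only if $\Lambda_\rho'(x)=0$.

The maps $x\mapsto\gamma^\pm_{\Lambda_\rho(x)}(x)$ are smooth involutions of $\Gamma_\rho$ which preserve $\Lambda_\rho$. They define an action of the dihedral group $G$ of order $2q$, whose orbits are the vertex sets of the closed trajectories. We set $\sgn(g)=-1$ for the reflections and $\sgn(g)=1$ for the rotations in $G$.

Only countably many points have a non-trivial stabiliser. Indeed, non-trivial rotations have no fixed points, because the minimal period is $q$. Suppose that $x_0$ is fixed by a reflection $g(x)=\iota_{\Lambda_\rho(x)}(x)$, where $\iota_\lambda=\gamma_\lambda^+\circ b_\lambda^j$. As $\iota_\lambda$ conjugates $T_\lambda$ to its inverse, $x_0$ is parabolic. Hence, $g'(x_0)=\iota'_{\Lambda_\rho(x_0)}(x_0)=-1$, and $x_0$ is an isolated fixed point of $g$.

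Representing the points of $\mathbb T$ in $[0,1)$, we define the Borel set
\begin{align}
Z_\rho=\{x\in\Gamma_\rho\mid \Lambda_\rho'(x)=0,\ x<gx\text{ for all }g\in G\backslash\{1\}\}.
\end{align}
The sets $gZ_\rho$, $g\in G$, are disjoint and cover the critical set of $\Lambda_\rho$ up to a countable set. Thus, $Z_\rho$ parametrises the parabolic closed trajectories. We equip it with Lebesgue measure.

\subsection{Main Results}

The first theorem needs no arithmetic condition on the rotation number.

\begin{thm} \label{thm:Irrational}
Let $\mathcal J$ be an open interval of simple parameters. Then,
\begin{align}
E(\{\lambda\in\mathcal J\mid\rot(\lambda)\notin\mathbb Q\})=0.
\end{align}
\end{thm}

Consequently, $E(\mathcal J)\mathcal H$ is the orthogonal sum of the spaces $E(I_\rho)\mathcal H$, $\rho\in\mathbb Q$. The second theorem identifies the summands.

\begin{thm} \label{thm:Rational}
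Let $\rho\in\mathbb Q$, and let $P_\rho$ be the restriction of $P$ to $E(I_\rho)\mathcal H$.
\begin{enumerate}
\item[(a)] The absolutely continuous part of $P_\rho$ is unitarily equivalent to multiplication by $\lambda$ on $L^2(I_\rho,\diff\lambda;\ell^2(\mathbb N))$.
\item[(b)] The singular part of $P_\rho$ is unitarily equivalent to multiplication by $\Lambda_\rho$ on $L^2(Z_\rho)$.
\end{enumerate}
\end{thm}

By Sard's theorem, $\Lambda_\rho$ maps Lebesgue measure on $\{\Lambda_\rho'\neq0\}$ to a measure equivalent to Lebesgue measure on $I_\rho$. The two theorems therefore give a geometric description of the spectral type.

\begin{cor} \label{cor:Type}
Let $S\subset\mathcal J$ be a Borel set. Then, $E(S)\neq0$ if and only if the boundary points which are periodic for some $b_\lambda$, $\lambda\in S$, form a set of positive length.
\end{cor}

In particular, the spectrum in $\mathcal J$ is pure point if and only if no $I_\rho$ has positive length. The singular part of $E$ in $\mathcal J$ is carried by the critical values of the functions $\Lambda_\rho$. This set has Hausdorff dimension zero, since the critical values of a $C^k$ function of one variable have vanishing $1/k$-dimensional measure \cite[Theorem~3.4.3]{federer1969}.

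\subsection{Convex Domains}

Suppose that $\Omega$ is convex with real-analytic boundary. The curvature has finitely many zeros, so all but finitely many $\lambda$ are simple. On each interval of simple parameters, the construction above yields real-analytic functions $\Lambda_\rho$. On a component of $\Gamma_\rho$, such a function is constant or has isolated critical points. Hence, there are only countably many critical values, and we obtain the following result.

\begin{thm} \label{thm:Analytic}
If $\Omega$ is convex with real-analytic boundary, then $P$ has no singular continuous spectrum.
\end{thm}

For such domains, every solution $\e^{\pm\I t\sqrt P}h$ of \eqref{eq:Sobolev} is the sum of an almost periodic solution and a solution which tends to zero in $L^2(\Omega)$ as $|t|\to\infty$. This follows from the Riemann--Lebesgue lemma and the compactness of the embedding $\mathcal H\subset L^2(\Omega)$.

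By \cite{fokin1994}, analyticity cannot be replaced by smoothness. However, smooth domains with singular spectrum are exceptional. Let $\mathcal C$ be the set of smooth domains with positively curved boundary, with the $C^\infty$ topology on their support functions. It is an open subset of a Fr\'echet space. The next theorem is proved in Appendix~\ref{appx:Generic}.

\begin{thm} \label{thm:Generic}
For all $\Omega$ in a dense $G_\delta$ subset of $\mathcal C$, the operator $P$ is purely absolutely continuous.
\end{thm}

\section{Reduction to the Boundary}
\label{sec:Reduction}

In this section, we turn approximate solutions of a cohomological equation on $\mathbb T$ into approximate solutions of $(P-\lambda)u=h$. We fix a compact interval $K\subset\mathcal J$, let $\lambda\in K$, and often omit the index $\lambda$. Constants $C$ are independent of $\lambda$ and $h$. Constants $C_h$ may also depend on $h\in\mathcal D$.

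\subsection{Two Extension Operators}

If a function $F$ on $\mathbb T$ is invariant under $\gamma^\pm$, then $F=f\circ\ell^\pm$ for a function $f$ of one variable. We denote by $Y^\pm F$ the function $f\circ\ell^\pm$ on $\overline\Omega$.

\begin{lem} \label{lem:Chords}
Let $F\in H^1(\mathbb T)$ be invariant under $\gamma^\pm$. Then, $Y^\pm F$ has trace $F$, and
\begin{align}
\|Y^\pm F\|_{H^1(\Omega)}\leq C\|F\|_{H^1(\mathbb T)}, \qquad \Box_\lambda Y^\pm F=0.
\end{align}
\end{lem}

\begin{proof}
The function $Y^\pm F$ is continuous on $\overline\Omega$, bounded by $\sup|F|$, and locally of class $H^1$ in $\Omega$. Integrating first along the chords, we obtain
\begin{align}
\int_\Omega|\nabla Y^\pm F|^2=\frac12\int_{\mathbb T}|F'(x)|^2\frac{d^\pm(x)}{|(\ell^\pm)'(x)|}\diff x.
\end{align}
The quotient is bounded by \eqref{eq:Monotonicity}. The equation follows from \eqref{eq:Factorisation}.
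\end{proof}

The second operator extends arbitrary boundary data. It loses no derivative in the estimate for $\Box_\lambda$.

\begin{lem} \label{lem:Extension}
There is a linear map $X:L^2(\mathbb T)\to L^2(\Omega)$ such that $Xr$ has trace $r$ for $r\in H^1(\mathbb T)$, and
\begin{align}
\|Xr\|_{H^k(\Omega)}\leq C\|r\|_{H^k(\mathbb T)}\quad(0\leq k\leq3), \qquad \|\Box_\lambda Xr\|_{H^{-1}(\Omega)}\leq C\|r\|_2.
\end{align}
\end{lem}

\begin{proof}
No boundary point is critical for both $\ell^+$ and $\ell^-$. We can therefore cover $\mathbb T$ by finitely many open arcs $U_j$ and choose signs $s_j$ such that $\ell^{s_j}$ has no critical point in $\overline{U_j}$. Let $(\theta_j)$ be a subordinate smooth partition of unity. Choose $\chi_j\in C_0^\infty(\mathbb R^2)$ equal to one on the support of $\theta_j$ and to zero on $\partial\Omega\backslash U_j$. Define $f_j$ by $f_j\circ\ell^{s_j}=\theta_jr$ on $U_j$, and by $f_j=0$ outside $\ell^{s_j}(U_j)$. Then,
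\begin{align}
Xr=\sum_j\chi_j\cdot(f_j\circ\ell^{s_j})
\end{align}
has trace $r$ and satisfies the first estimate. The second one follows from
\begin{align}
\partial_+\partial_-\big(\chi_j\cdot(f_j\circ\ell^{s_j})\big)=\partial_{s_j}\big((\partial_{-s_j}\chi_j)\cdot(f_j\circ\ell^{s_j})\big).
\end{align}
The same arcs and cutoffs can be used for nearby $\lambda$, so the constants are uniform on $K$.
\end{proof}

\subsection{Approximate Solutions}

For $h\in\mathcal D$, we choose $\Phi_\lambda\in C^\infty(\overline\Omega)$, smoothly in $\lambda\in\mathcal J$, such that $\Box_\lambda\Phi_\lambda=\Delta h$. To do so, extend $\Delta h$ smoothly to $\mathbb R^2$ and integrate in $\ell^+$ and $\ell^-$. For $h=0$, we take $\Phi_\lambda=0$. We set
\begin{align}
\varphi_\lambda=\Phi_\lambda|_{\partial\Omega}, \qquad \psi^\pm_\lambda=\varphi_\lambda-\varphi_\lambda\circ\gamma_\lambda^\pm.
\end{align}

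Let $W\in H^1_{\mathrm{loc}}(\mathbb R)$ have a periodic derivative. We regard it as an approximate solution of $W-W\circ b=\psi^-$ modulo constants. Its \textit{error} is the periodic function
\begin{align} \label{eq:Error}
\eta=\psi^-+W\circ b-W-c,
\end{align}
where the constant $c$ can be chosen freely. The function $F^+=\frac12(W+W\circ\gamma^+)$ is periodic, because $\gamma^+$ reverses orientation. We decompose $\varphi-F^+=F^-+r$, where $F^-$ is even and $r$ is odd under $\gamma^-$, and define
\begin{align} \label{eq:Ansatz}
u(h,W)=\Phi_\lambda-Y^+F^+-Y^-F^--Xr.
\end{align}
This function does not change if a constant is added to $W$.

\begin{prop} \label{prop:Reduction}
The function $u=u(h,W)$ belongs to $\mathcal H$. With $z=h-(P-\lambda)u$, we have
\begin{align} \label{eq:Reduction}
\|u\|\leq C\big(\|\Phi_\lambda\|_{C^1(\overline\Omega)}+\|W'\|_2\big), \qquad \|r\|_2+\|z\|\leq C\|\eta\|_2.
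\end{align}
If $W$ is smooth, then $\|z\|_{H^3(\Omega)}\leq C\|\eta\|_{H^3(\mathbb T)}$.
\end{prop}

\begin{proof}
The trace of $u$ is $\varphi-F^+-F^--r=0$. Taking $W(0)=0$, we obtain the bound on $u$ from Lemmas~\ref{lem:Chords} and~\ref{lem:Extension}. Since $\psi^-$ is odd under $\gamma^-$ and $b\circ\gamma^-=\gamma^+$,
\begin{align}
\eta-\eta\circ\gamma^-=2\psi^-+W\circ b-W-W\circ\gamma^++W\circ\gamma^-=2\psi^--2(F^+-F^+\circ\gamma^-)=4r.
\end{align}
Moreover, $\Box_\lambda u=\Delta h-\Box_\lambda Xr$, that is, $z=\Delta^{-1}\Box_\lambda Xr$. The remaining bounds follow from Lemma~\ref{lem:Extension} and elliptic regularity.
\end{proof}

For $h=0$, this construction produces approximate eigenfunctions. We need their scalar products with smooth vectors.

\begin{lem} \label{lem:Green}
Let $u=u(0,W)$, with error $\eta=W\circ b-W-c$. Let $h\in\mathcal D$, and let $\psi^+$ be the function associated with $h$. Then,
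\begin{align}
|\scp{u}{h}|\geq\sqrt{\lambda(1-\lambda)}\,\Big|\int_{\mathbb T}\psi^+\overline{W'}\diff x\Big|-C_h\|\eta\|_2.
\end{align}
\end{lem}

\begin{proof}
Write $u=-f\circ\ell^+-Y^-F^--Xr$, where $f\circ\ell^+=Y^+F^+$. As $u\in\mathcal H$ and $\Delta h=\Box_\lambda\Phi_\lambda$, integration by parts gives
\begin{align}
\frac{\scp{u}{h}}{4\lambda(1-\lambda)}=-\int_\Omega\partial_+\overline u\,\partial_-\Phi_\lambda=\int_\Omega\overline{f'(\ell^+)}\,\partial_-\Phi_\lambda+\int_\Omega\partial_+\overline{Xr}\,\partial_-\Phi_\lambda.
\end{align}
Another integration by parts bounds the last term by $C_h(\|r\|_2+\|Xr\|_{L^2(\Omega)})\leq C_h\|\eta\|_2$. In the other term, we use $\diff\ell^+\diff\ell^-=2\sqrt{\lambda(1-\lambda)}\diff y$ and integrate along the chords. The result is $\pm(2\sqrt{\lambda(1-\lambda)})^{-1}$ times
\begin{align}
\int_{\mathbb T}\varphi\,\overline{(F^+)'}\diff x=\frac12\int_{\mathbb T}(\varphi-\varphi\circ\gamma^+)\overline{W'}\diff x,
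\end{align}
which proves the lemma.
\end{proof}

\section{Resolvent Estimates at Rational Rotation Numbers}
\label{sec:Estimates}

In this section, $\rho=p/q$ is fixed, $\Lambda=\Lambda_\rho$, and $\lambda\in I=I_\rho\cap K$. Constants may depend on $\rho$. Let $K'\subset\mathcal J$ be a compact interval containing $K$ in its interior, and let $Q$ be the compact set $\Lambda^{-1}(K')$. As $\partial_\lambda v_\lambda$ is bounded above and below on $K'$, the function $v=v_\lambda$ satisfies
\begin{align} \label{eq:vLambda}
C^{-1}|\Lambda-\lambda|\leq|v|\leq C|\Lambda-\lambda|\quad\text{on }Q, \qquad |v|\geq C^{-1}\quad\text{on }\mathbb T\backslash Q.
\end{align}
To pass from $T=T_\lambda$ to $b$, let $V$ be a primitive of $w\in L^2(\mathbb T)$ and set $W_w=\sum_{j=0}^{q-1}V\circ b^j$. Then,
\begin{align} \label{eq:Ww}
\|W_w'\|_2\leq C\|w\|_2, \qquad W_w(b(x))-W_w(x)=\int_x^{Tx}w+p\int_{\mathbb T}w.
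\end{align}

\subsection{Distortion Estimates}

Choose $M\geq1$ such that $M^{-1}\leq T'\leq M$, $|T''|\leq M$, and $|T''/T'|\leq M$ for all $\lambda\in I$. We write $[x,Tx]$ for the interval between $x$ and $Tx$, in either order. The following lemma is the classical distortion argument of Denjoy.

\begin{lem} \label{lem:Distortion}
Let $v(x)\neq0$. For $\xi\in[x,Tx]$ and $n\in\mathbb Z$,
\begin{gather}
M^{-1}\leq\frac{v(\xi)}{v(x)}\leq M, \qquad |v(\xi)-v(x)|\leq|v(x)|\big(|v'(x)|+M|v(x)|\big), \label{eq:Comparable}\\
\sum_{k\in\mathbb Z}|v(T^kx)|\leq1, \qquad \e^{-M}\leq\frac{(T^n)'(x)\,v(x)}{v(T^nx)}\leq\e^M. \label{eq:Distortion}
\end{gather}
\end{lem}

\begin{proof}
For the first estimate, compare $v(\xi)=(T\xi-Tx)+(Tx-\xi)$ with $v(x)=(\xi-x)+(Tx-\xi)$, where all terms have the same sign. The second is Taylor's formula. The orbit of $x$ is monotone and lies between two consecutive fixed points of $T$, which gives the third. Finally, for $n\geq0$, we have $v(T^nx)=(T^n)'(\xi)v(x)$ for some $\xi\in[x,Tx]$, and
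\begin{align}
|\log(T^n)'(\xi)-\log(T^n)'(x)|\leq M\sum_{k=0}^{n-1}|v(T^kx)|\leq M.
\end{align}
The case $n<0$ follows by replacing $x$ with $T^nx$.
\end{proof}

Away from the fixed points, the cohomological equation can be solved exactly.

\begin{lem} \label{lem:Exact}
For $\Psi\in C^1(\mathbb T)$, there is a periodic measurable function $w_0$ such that, whenever $v(x)\neq0$,
\begin{align}
\Psi(x)+\int_x^{Tx}w_0=0, \qquad |w_0(x)|\leq\frac{C\|\Psi\|_{C^1}}{|v(x)|}.
\end{align}
\end{lem}

\begin{proof}
Set $w_0=0$ where $v=0$. In each component of $\{v\neq0\}$, choose a point $a$, compatibly with integer translations. The images of $[a,Ta)$ under the powers of $T$ partition the component. Set $w_0=-\Psi(a)/v(a)$ on $[a,Ta)$, and extend $w_0$ in both directions by
\begin{align}
w_0(Tx)T'(x)=w_0(x)-\Psi'(x).
\end{align}
The locally Lipschitz function $\Psi(x)+\int_x^{Tx}w_0$ has derivative zero and vanishes at $a$. Hence, it vanishes on the component. For $x\in[a,Ta)$ and $n\in\mathbb Z$, the recursion and \eqref{eq:Distortion} give
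\begin{align}
|w_0(T^nx)(T^n)'(x)-w_0(x)|\leq\|\Psi\|_{C^1}\sum_{k\in\mathbb Z}(T^k)'(x)\leq\frac{\e^M\|\Psi\|_{C^1}}{|v(x)|}.
\end{align}
By Lemma~\ref{lem:Distortion}, it follows that $|w_0(T^nx)v(T^nx)|\leq\e^M(M+\e^M)\|\Psi\|_{C^1}$.
\end{proof}

\subsection{The Regularised Equation}

We regularise $w_0$ on two scales $\varepsilon\leq\tau$. Where $|v|$ is small compared with $\tau$, we replace it by a function which depends only on the local value of $\Psi$.

\begin{prop} \label{prop:Regularised}
Let $\Psi\in C^1(\mathbb T)$ and $0<\varepsilon\leq\tau\leq1$. There is $w\in L^\infty(\mathbb T)$ such that $\eta(x)=\Psi(x)+\int_x^{Tx}w$ satisfies
\begin{align} \label{eq:Regularised}
\varepsilon^2\|w\|_2^2+\|\eta\|_2^2\leq C\int_{\mathbb T}\frac{\varepsilon^2|\Psi|^2}{v^2+\varepsilon^2}\diff x+C\|\Psi\|_{C^1}^2\Big(\tau+\int_{\mathbb T}\frac{\varepsilon^2}{v^2+\tau^2}\diff x\Big).
\end{align}
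\end{prop}

\begin{proof}
We may assume that $\|\Psi\|_{C^1}=1$. With $w_0$ from Lemma~\ref{lem:Exact}, define
\begin{align}
\chi=\min\{1,|v|/\tau\}, \qquad w_1=-\frac{\Psi}{v+\I\varepsilon}, \qquad w=\chi w_0+(1-\chi)w_1.
\end{align}
Then, $|w|\leq|w_1|+C/(|v|+\tau)$, which gives the required bound on $w$. We claim that
\begin{align} \label{eq:PointwiseError}
|\eta|\leq\varepsilon|w_1|+C(|v'|+|v|)\mathbf 1_{\{|v|\leq M\tau\}}.
\end{align}
If $v(x)=0$, then $|\eta(x)|=|\Psi(x)|=\varepsilon|w_1(x)|$. If $|v(x)|>M\tau$, then $\chi=1$ on $[x,Tx]$, and $\eta(x)=0$. In the remaining case, Lemma~\ref{lem:Exact} yields
\begin{align} \label{eq:ErrorSplit}
\eta(x)=(1-\chi(x))\Big(\Psi(x)+\int_x^{Tx}w_1\Big)+\int_x^{Tx}(\chi(\xi)-\chi(x))(w_0-w_1)(\xi)\diff\xi.
\end{align}
Put $\delta=|v'(x)|+|v(x)|$. By \eqref{eq:Comparable}, for $\xi\in[x,Tx]$,
\begin{align}
|\chi(\xi)-\chi(x)|\leq C\delta, \qquad |w_0(\xi)|+|w_1(\xi)|\leq\frac{C}{|v(x)|}, \qquad |w_1(\xi)-w_1(x)|\leq\frac{C\delta}{|v(x)|}.
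\end{align}
The interval $[x,Tx]$ has length $|v(x)|$, and $\Psi+vw_1=-\I\varepsilon w_1$. Thus, \eqref{eq:ErrorSplit} implies \eqref{eq:PointwiseError}. To integrate the square of \eqref{eq:PointwiseError}, we use
\begin{align}
\int_{\{|v|\leq M\tau\}}(v')^2\diff x\leq C\int_{\mathbb T}\frac{\tau^2(v')^2}{v^2+\tau^2}\diff x=-C\tau\int_{\mathbb T}v''\arctan(v/\tau)\diff x\leq C\tau,
\end{align}
and $v^2\leq M^2\tau$ on the same set.
\end{proof}

\subsection{Upper and Lower Bounds}

For $h\in\mathcal D$, we define a smooth function on $\Gamma_\rho$ by taking the alternating sum over the vertices of a closed trajectory:
\begin{align} \label{eq:Amplitude}
a_h(x)=\sum_{g\in G}\sgn(g)\,\varphi_{\Lambda(x)}(gx).
\end{align}
Since the characteristic lines meet $\Omega$ in connected sets, two solutions of $\Box_\lambda\Phi=\Delta h$ differ by the sum of a function of $\ell^+$ and a function of $\ell^-$. Such functions do not contribute to \eqref{eq:Amplitude}. Hence, $a_h$ is independent of the choice of $\Phi_\lambda$ and linear in $h$. Clearly, $|a_h|$ is invariant under $G$. Moreover, on $Q$,
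\begin{align} \label{eq:AmplitudeSums}
\Big|a_h-\sum_{j=0}^{q-1}\psi^-_\lambda\circ b_\lambda^j\Big|+\Big|a_h-\sum_{j=0}^{q-1}\psi^+_\lambda\circ b_\lambda^{-j}\Big|\leq C_h|\Lambda-\lambda|,
\end{align}
because both sums are smooth in $(\lambda,x)$ and equal $a_h(x)$ for $\lambda=\Lambda(x)$.

Let $\nu$ and $\nu_h$ be the images under $\Lambda$ of the measures $\diff x$ and $|a_h|^2\diff x$ on $Q$.

\begin{prop} \label{prop:Upper}
For $h\in\mathcal D$, $\lambda\in I$, $N\geq1$, and $0<\varepsilon\leq1/N$,
\begin{align}
\Pi_\varepsilon\mu_h(\lambda)\leq C\,\Pi_\varepsilon\nu_h(\lambda)+\frac{C_h}{N}\,\Pi_{N\varepsilon}\nu(\lambda)+C_hN,
\end{align}
with constants independent of $N$ and $\varepsilon$.
\end{prop}

\begin{proof}
Set
\begin{align}
\Psi=\frac1q\sum_{j=0}^{q-1}\psi^-\circ b^j, \qquad W_*=\frac1q\sum_{j=0}^{q-1}\sum_{0\leq k<j}\psi^-\circ b^k,
\end{align}
so that $\psi^-+W_*\circ b-W_*=\Psi$. Take $w$ and $\eta$ from Proposition~\ref{prop:Regularised}, with $\tau=N\varepsilon$. By \eqref{eq:Ww}, $\eta$ is the error of $W=W_*+W_w$ in the sense of \eqref{eq:Error}. Proposition~\ref{prop:Reduction} gives $h=(P-\lambda)u+z$, and therefore
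\begin{align}
\varepsilon\|(P-\lambda-\I\varepsilon)^{-1}h\|\leq\varepsilon\|u\|+\|z\|\leq C_h\varepsilon+C\varepsilon\|w\|_2+C\|\eta\|_2.
\end{align}
We square this inequality and insert \eqref{eq:Regularised}. By \eqref{eq:vLambda}, the integrals over $\mathbb T\backslash Q$ contribute at most $C_h\varepsilon^2$. On $Q$, we use \eqref{eq:vLambda} and the bound $|\Psi|\leq|a_h|+C_h|\Lambda-\lambda|$ from \eqref{eq:AmplitudeSums}. Since $\varepsilon^2\leq N\varepsilon$, we arrive at
\begin{align}
\varepsilon\Pi_\varepsilon\mu_h(\lambda)\leq C\int\frac{\varepsilon^2\diff\nu_h(t)}{(t-\lambda)^2+\varepsilon^2}+C_h\int\frac{\varepsilon^2\diff\nu(t)}{(t-\lambda)^2+N^2\varepsilon^2}+C_hN\varepsilon.
\end{align}
Division by $\varepsilon$ gives the claim.
\end{proof}

\begin{prop} \label{prop:Lower}
For $h\in\mathcal D$, $\lambda\in I$, and $0<\varepsilon\leq1$,
\begin{align}
\nu_h(B_\varepsilon(\lambda))\leq C\varepsilon\,\Pi_\varepsilon\mu_h(\lambda)+C_h\varepsilon^2.
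\end{align}
\end{prop}

\begin{proof}
Let $w=a_h$ on $\{x\in Q\mid|\Lambda(x)-\lambda|\leq\varepsilon\}$, and $w=0$ elsewhere. Then, $\|w\|_2^2=\nu_h(B_\varepsilon(\lambda))$. Consider $u=u(0,W_w)$, whose error is $\eta(x)=\int_x^{Tx}w$. If $w(\xi)\neq0$ for some $\xi\in[x,Tx]$, then $|v(x)|\leq M|v(\xi)|\leq C\varepsilon$. Hence, $|\eta(x)|\leq\int_{x-C\varepsilon}^{x+C\varepsilon}|w|$, and Young's inequality gives $\|\eta\|_2\leq C\varepsilon\|w\|_2$. By Proposition~\ref{prop:Reduction},
\begin{align} \label{eq:Duality}
|\scp{u}{h}|\leq\|(P-\lambda+\I\varepsilon)u\|\,\|(P-\lambda-\I\varepsilon)^{-1}h\|\leq C\|w\|_2\big(\varepsilon\Pi_\varepsilon\mu_h(\lambda)\big)^{1/2}.
\end{align}
On the other hand,
\begin{align}
\int_{\mathbb T}\psi^+\overline{W_w'}\diff x=\int_{\mathbb T}\sum_{j=0}^{q-1}(\psi^+\circ b^{-j})\,\overline w\diff x.
\end{align}
By \eqref{eq:AmplitudeSums}, this differs from $\|w\|_2^2$ by at most $C_h\varepsilon\|w\|_2$. Lemma~\ref{lem:Green} now gives $|\scp{u}{h}|\geq C^{-1}\|w\|_2^2-C_h\varepsilon\|w\|_2$. Comparison with \eqref{eq:Duality} completes the proof.
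\end{proof}

\subsection{Regular Values}

At a regular value of $\Lambda$, further approximate eigenfunctions are obtained from the non-periodic trajectories.

\begin{prop} \label{prop:Regular}
Let $\lambda\in I$ be a regular value of $\Lambda$. There is an infinite-dimensional subspace $\mathcal N\subset L^2(\Omega)$ such that, for every $u_0\in\mathcal N$, there is $c<\infty$ with
\begin{align}
\Big|\int_\Omega\overline{u_0}\,\Delta h\Big|^2\leq c\liminf_{\varepsilon\downarrow0}\Pi_\varepsilon\mu_h(\lambda), \qquad h\in\mathcal D.
\end{align}
\end{prop}

\begin{proof}
The function $v$ has finitely many zeros on $\mathbb T$, all simple. The group generated by $\gamma^+$ and $\gamma^-$ contains the powers of $T$ as a subgroup of finite index. It therefore acts properly discontinuously on $\{v\neq0\}$. Each of its reflections fixes only two points, so there is an open arc $U\subset\{v\neq0\}$ whose images are pairwise disjoint. Given $F_0\in C_0^\infty(U)$, let $F$ be the sum of all translates of $F_0$. It is bounded, invariant under $\gamma^\pm$, and smooth on $\{v\neq0\}$. By \eqref{eq:Distortion}, $|F'|\leq c/|v|$. Here and below, $c$ may depend on $F_0$ and $\lambda$.

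Set $u_0=Y^-F-Y^+F\in L^\infty(\Omega)$. If $u_0=0$, then $Y^+F$ is annihilated by $\partial_+$ and $\partial_-$. In that case, $F$ is constant and $F_0=0$. Hence, the functions $u_0$ form an infinite-dimensional space $\mathcal N$.

Let $\chi=\min\{1,|v|/\varepsilon\}$, and let $u_\varepsilon=u(0,\chi F)$. The function $\chi F$ is Lipschitz, with $|(\chi F)'|\leq c/(|v|+\varepsilon)$. Its error $(\chi\circ b-\chi)F$ is bounded and vanishes outside a set of length $c\varepsilon$. Proposition~\ref{prop:Reduction} gives $\|(P-\lambda+\I\varepsilon)u_\varepsilon\|^2\leq c\varepsilon$, and hence
\begin{align}
\Big|\int_\Omega\overline{u_\varepsilon}\,\Delta h\Big|^2=|\scp{u_\varepsilon}{h}|^2\leq c\,\Pi_\varepsilon\mu_h(\lambda).
\end{align}
As $\varepsilon\downarrow0$, the functions $F^\pm$ in \eqref{eq:Ansatz} converge boundedly to $\pm F$ on $\{v\neq0\}$, and $\|r\|_2\to0$. Thus, $u_\varepsilon\to u_0$ in $L^2(\Omega)$.
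\end{proof}

\section{Proofs of Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:Irrational}]
We use the following theorem of Avila and Kocsard \cite{avila2011}: if an orientation-preserving $C^\infty$ diffeomorphism $b$ of $\mathbb T$ has irrational rotation number, then every $b$-invariant distribution is a multiple of the invariant probability measure. By the Hahn--Banach theorem, the functions $W-W\circ b+c$, with $W\in C^\infty(\mathbb T)$ and $c\in\mathbb C$, are then dense in $C^\infty(\mathbb T)$.

Let $h\in\mathcal D$ and $\rot(\lambda)\notin\mathbb Q$. We can thus make the error \eqref{eq:Error} arbitrarily small in $H^3(\mathbb T)$. By Proposition~\ref{prop:Reduction}, $h=(P-\lambda)u+z$, where $u\in\mathcal H$ and $z$ is arbitrarily small in $\mathcal K=H^3(\Omega)\cap\mathcal H$.

The embedding $\mathcal K\subset\mathcal H$ is Hilbert--Schmidt. Indeed, after applying $\Delta$, it factors through $H^1(\Omega)\subset L^2(\Omega)\subset H^{-1}(\Omega)$. By Weyl's law, the singular values of each of these two embeddings are $O(n^{-1/2})$. Proposition~\ref{prop:Vanishing} now shows that $\mu_h$ vanishes on $\{\lambda\in\mathcal J\mid\rot(\lambda)\notin\mathbb Q\}$. Since $\mathcal D$ is dense, the theorem follows.
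\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Rational}]
(a) Let $\mathcal D_0$ be the linear span of a countable subset of $\mathcal D$ such that $\Delta\mathcal D_0$ is dense in $L^2(\Omega)$. Represent the absolutely continuous part of $P$ as multiplication by $\lambda$ on a direct integral $\int^\oplus\mathfrak h_\lambda\diff\lambda$. By Fatou's theorem, for almost every $\lambda$ there is a linear map $\mathcal D_0\ni h\mapsto h(\lambda)\in\mathfrak h_\lambda$ such that
\begin{align}
\lim_{\varepsilon\downarrow0}\Pi_\varepsilon\mu_h(\lambda)=\pi\|h(\lambda)\|^2.
\end{align}
By Sard's theorem, almost every $\lambda\in I_\rho$ is also a regular value. For such $\lambda$, Proposition~\ref{prop:Regular} provides infinitely many linearly independent functionals on $\mathcal D_0$ which vanish on the kernel of $h\mapsto h(\lambda)$. Hence, $\dim\mathfrak h_\lambda=\infty$.

(b) We use the notation of Section~\ref{sec:Estimates} and set $Z=Z_\rho\cap\Lambda^{-1}(I)$. It suffices to show that $P$ on $E^\sing(I)\mathcal H$ is unitarily equivalent to multiplication by $\Lambda$ on $L^2(Z)$. Indeed, such an equivalence restricts to Borel subsets of $K$, and $\mathcal J$ is a countable disjoint union of relatively compact intervals.

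Propositions~\ref{prop:Upper}, \ref{prop:Lower}, and~\ref{prop:Comparison} give the following inequalities of measures on $I$:
\begin{align}
\mu_h^\sing\leq C\nu_h^\sing+\frac{C_h}{N}\nu^\sing, \qquad \nu_h^\sing\leq C\mu_h^\sing.
\end{align}
We let $N\to\infty$. By Sard's theorem, $\nu_h^\sing$ is the image of $|a_h|^2\diff x$ on the critical set of $\Lambda$ in $Q$. Over $I$, this set is the union of the sets $gZ$ up to a null set. The function $|a_h|$ is $G$-invariant, and $|g'|$ is bounded above and below on $Q$. Therefore, for all Borel sets $S\subset I$,
\begin{align} \label{eq:TwoSided}
C^{-1}\|E^\sing(S)h\|^2\leq\int_{Z\cap\Lambda^{-1}(S)}|a_h|^2\diff x\leq C\|E^\sing(S)h\|^2,
\end{align}
where $C$ is independent of $h\in\mathcal D$. For finite Borel partitions $(S_k)$ of $I$ and $h_k\in\mathcal D$, set
\begin{align}
J\Big(\sum_kE^\sing(S_k)h_k\Big)=\sum_k(\mathbf 1_{S_k}\circ\Lambda)\,a_{h_k}|_Z.
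\end{align}
By \eqref{eq:TwoSided}, $J$ is well defined and extends to an isomorphism from $E^\sing(I)\mathcal H$ onto a closed subspace of $L^2(Z)$. It intertwines $P$ with multiplication by $\Lambda$.

It remains to prove that $J$ is onto. For $\Phi\in C^\infty(\overline\Omega)$, define $A\Phi(x)=\sum_g\sgn(g)\Phi(y(gx))$. Given $\lambda\in I$, the vector $h=\Delta^{-1}\Box_\lambda\Phi\in\mathcal D$ satisfies $a_h=A\Phi$ on $\Lambda^{-1}(\lambda)$. Let $\delta>0$. By compactness of $\Lambda^{-1}(I)$, we have $|a_h-A\Phi|<\delta$ on the preimage of a neighbourhood of $\lambda$ in $I$. Finitely many such neighbourhoods cover $I$. Thus, $A\Phi|_Z$ is a uniform limit of elements of the range of $J$, and belongs to this range.

Now let $w\in L^2(Z)$ be orthogonal to the range. The complex measure $\sum_g\sgn(g)\,g_*(\overline w\diff x)$ annihilates all smooth functions on $\mathbb T$, so it vanishes. Its restriction to $Z$ is $\overline w\diff x$, because the sets $gZ$ are disjoint. Hence, $w=0$. The unitary factor in the polar decomposition of $J$ is the required equivalence.
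\end{proof}

\appendix

\section{Two Criteria for Spectral Measures}

The first criterion is a form of the principle that a spectral measure is carried by the parameters which admit a generalised eigenfunction \cite{berezanskii1968}. We include a direct proof.

\begin{prop} \label{prop:Vanishing}
Let $\mathcal K\subset\mathcal H$ be a Hilbert space with Hilbert--Schmidt embedding, $h\in\mathcal H$, and $S\subset[0,1]$ a Borel set. Assume that, for every $\lambda\in S$ and $\delta>0$, we can write $h=(P-\lambda)u+z$ with $u\in\mathcal H$ and $\|z\|_{\mathcal K}\leq\delta$. Then, $\mu_h(S)=0$.
\end{prop}

\begin{proof}
Let $(z_n)$ be an orthonormal basis of $\mathcal K$. The measure $\sigma=\sum_n\mu_{z_n}$ is finite, and $\mu_z\leq\|z\|_{\mathcal K}^2\sigma$ by the Cauchy--Schwarz inequality. Fix $\delta>0$. If $B$ is an open interval of sufficiently small radius $\varepsilon\leq1$ centred at $\lambda\in S$, then
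\begin{align}
\mu_h(B)\leq2\varepsilon^2\|u\|^2+2\delta^2\sigma(B)\leq2\delta^2\big(|B|+\sigma(B)\big).
\end{align}
A compact set $S'\subset S$ can be covered by finitely many of these intervals in such a way that no point lies in more than two of them. Hence, $\mu_h(S')\leq4\delta^2(3+\sigma(\mathbb R))$. Let $\delta\to0$ and use inner regularity.
\end{proof}

\begin{prop} \label{prop:Comparison}
Let $\sigma,\sigma_1,\sigma_2$ be finite measures on $\mathbb R$, $I$ a compact set, $N\geq1$, and $c\geq0$. Assume that, for all $\lambda\in I$ and $0<\varepsilon<\varepsilon_0$,
\begin{align}
\sigma(B_\varepsilon(\lambda))\leq\varepsilon\big(\Pi_\varepsilon\sigma_1(\lambda)+\Pi_{N\varepsilon}\sigma_2(\lambda)+c\big).
\end{align}
Then, $\sigma^\sing\leq4\pi(\sigma_1^\sing+\sigma_2^\sing)$ on $I$.
\end{prop}

\begin{proof}
If $|\lambda-\lambda'|\leq\tau$, then $\Pi_{2\tau}\sigma_j(\lambda')\leq4\Pi_\tau\sigma_j(\lambda)$. If $B_\varepsilon(\lambda)$ contains a point $\lambda'\in I$, it is contained in $B_{2\varepsilon}(\lambda')$. Thus, for all $\lambda\in\mathbb R$ and $\varepsilon<\varepsilon_0/2$,
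\begin{align}
\varepsilon^{-1}\sigma(I\cap B_\varepsilon(\lambda))\leq8\big(\Pi_\varepsilon\sigma_1(\lambda)+\Pi_{N\varepsilon}\sigma_2(\lambda)+c\big).
\end{align}
We integrate against a non-negative continuous function with compact support and let $\varepsilon\downarrow0$. This gives $2\sigma|_I\leq8\pi(\sigma_1+\sigma_2)+8c\diff\lambda$. It remains to take singular parts.
\end{proof}

\section{Generic Convex Domains}
\label{appx:Generic}

\begin{proof}[Proof of Theorem~\ref{thm:Generic}]
For $\Omega\in\mathcal C$, we parametrise the boundary by the angle of the outer normal, so that a full turn is $2\pi$. The involution $\gamma_\alpha$ associated with $y_1\cos\alpha+y_2\sin\alpha$ is defined for all $\alpha\in\mathbb R$. Its lift with $\gamma_\alpha(\alpha)=\alpha$ satisfies $\gamma_{\alpha+\pi}=\gamma_\alpha+2\pi$. Hence, $b=\gamma_\alpha\circ\gamma_{-\alpha}$ increases from the identity at $\alpha=0$ to a full turn at $\alpha=\pi/2$. The rotation numbers which occur thus lie in $(0,1)$, and each $\Lambda_\rho$ is defined on the whole circle. By the implicit function theorem, it depends continuously on $\Omega$ in the $C^1$ norm.

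It follows that the set $\mathcal C_{\rho,n}$ of domains for which the critical set of $\Lambda_\rho$ has measure less than $1/n$ is open. On the intersection of all these sets, $P$ is purely absolutely continuous by Theorems~\ref{thm:Irrational} and~\ref{thm:Rational}. By Baire's theorem, we need only prove that $\mathcal C_{\rho,n}$ is dense. It contains every real-analytic domain in $\mathcal C$ with non-constant $\Lambda_\rho$. Real-analytic domains are dense, and being non-constant is an open condition. It therefore suffices to show that a constant $\Lambda_\rho=\lambda$ can be made non-constant by an arbitrarily small perturbation.

Choose a closed trajectory with $2q$ distinct vertices, one vertex $y_0$ of it, and a second closed trajectory. Add to the support function a small non-negative bump which is positive at the normal angle of $y_0$ and vanishes near the normal angles of all other vertices of the two trajectories. The second trajectory persists, so the new function $\Lambda_\rho$ still takes the value $\lambda$. The point $y_0$ becomes an interior point, while the other vertices of the first trajectory stay on the boundary. The two chords through $y_0$ now extend to two distinct boundary points. We obtain a trajectory of $2q$ chords which does not close at the parameter $\lambda$. Hence, the new function $\Lambda_\rho$ is not constant.
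\end{proof}

\end{document}
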